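# The character of the cohomology of local shtuka spaces on the whole strongly regular locus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hansen–Kaletha–Weinstein computed the character of $R\Gamma(G,b,\mu)[\rho]$ at elliptic elements. Gulotta extended this to strongly regular elements that do not occur on a more special Newton stratum. We remove the restriction on the element. We give a closed formula for all $b$ and $\mu$, valid for every $\rho$ when $G$ is classical, and for transfers of stable characters when $G$ is arbitrary. We also prove Shin's averaging formula in the same generality, and the Harris–Viehmann induction formula for all $G$ and $\rho$. As in the two earlier papers, we work in the Grothendieck group and ignore the Weil group action.

## 1. Introduction

### 1.1 Previous results

Let $F/\mathbb Q_p$ be finite, let $G/F$ be connected reductive, and let $\rho$ be a finite length representation of $G_b(F)$. Let $\pi=R\Gamma(G,b,\mu)[\rho]$ be the $\rho$-part of the cohomology of the local shtuka space. The best results I know on the class of $\pi$ are these.

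* Hansen–Kaletha–Weinstein [HKW, Theorem 6.5.2] compute $\Theta_\pi(g)$ for basic $b$ and elliptic $g$. They deduce the Kottwitz conjecture, without Weil action, up to a non-elliptic error term.
* Gulotta [Gul, Theorem 1.0.2] allows any $b$, and any strongly regular $g$ that is not stably conjugate into $G_{b'}(F)$ for a proper specialization $b'\in B(G,\mu)$. For trivial $\rho$ he also treats a basic $b$ with a single specialization.
* For unramified Rapoport–Zink spaces of EL type, Shin [Shi] proved a formula for a sum over all $b$. Bertoloni Meli extended it to PEL type under several assumptions. Assuming the Harris–Viehmann conjecture, he inverted it in the EL case, and he conjectured an endoscopic generalization [BM1, BM2]. These results include the Weil action.
* The Harris–Viehmann conjecture is known in the Hodge–Newton reducible case [HI]. There are finer results for suitably generic parameters [Ham, Ngu], and a conditional proof of the categorical conjecture for $\mathrm{GL}_n$ [HM].

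### 1.2 Notation

Fix a uniformizer $\varpi$. Let $\sigma$ be the Frobenius of $\breve F$, let $\Gamma=\mathrm{Gal}(\bar F/F)$, and let $\Lambda=\overline{\mathbb Q}_\ell\cong\mathbb C$ with $\ell\ne p$.

For a reductive $F$-group $J$, let $A_J$ be its split centre and put $\mathfrak a_J=X_*(A_J)_{\mathbb R}$. Let $R(J)$ be the Grothendieck group of finite length representations of $J(F)$, tensored with $\Lambda$. Parabolic induction $\mathrm{ind}$ and Jacquet modules $r_P$ are normalized, and $\tilde\Theta_\pi=|D^J|^{1/2}\Theta_\pi$ is the normalized character. For a Levi subgroup $L$ and a subgroup $Z$ of $J$, put
$$(J/L)^Z=\{w\in J(F)/L(F): Z\subset {}^wL\}.$$

From now on $G$ is quasi-split. For basic $b_0$ we have $\mathrm{Bun}_{G_{b_0}}\cong\mathrm{Bun}_G$, so the inner forms $G_{b_0}$ are treated at the same time. Remark 7.1 reduces arbitrary groups to these.

Let $V_\mu$ be the representation of $\hat G$ of highest weight $\mu$. We index the Hecke operators $T_V$ so that $R\Gamma(G,b,\mu)[\rho]=i_1^*T_{V_\mu}i_{b*}\rho$ [HKW, Proposition 6.4.5]. Let $\nu_b$ and $\kappa(b)$ be the Newton and Kottwitz invariants. Put $\epsilon(b)=(-1)^{\langle2\rho_G,\kappa(b)\rangle}$. Let $\delta_b$ be the character $|\det\mathrm{Ad}|$ of $G_b(F)$ on the sum of the negative $\nu_b$-weight spaces of $\mathrm{Lie}\,G$. For basic $b_0$ define
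$$\mathsf M_{G,V}^{b_0,b}(\rho)=\epsilon(b_0)\epsilon(b)\,\big[i_{b_0}^*T_Vi_{b*}(\delta_b^{1/2}\otimes\rho)\big]\in R(G_{b_0}).$$
Thus
$$[R\Gamma(G,b,\mu)[\rho]]=(-1)^{\langle 2\rho_G,\mu\rangle}\,\mathsf M^{1,b}_{G,V_\mu}(\delta_b^{-1/2}\otimes\rho).$$

A *pair* $(t,\beta)$ consists of a strongly regular $t\in G(F)$, with centralizer $T$, and a class
$$\beta\in B(T)=X_*(T)_\Gamma=X^*(\hat T^\Gamma).$$
It represents the element $t\in G_\beta(F)$. Every element of every $G_b(F)$ that is strongly regular in $G$ is represented by a pair (Lemma 2.1).

Call $G$ *classical* if it is a product of Weil restrictions of quasi-split groups $\mathrm{GL}_n$, $\mathrm U_n$, $\mathrm{Sp}_{2n}$, $\mathrm{SO}_n$. Levi subgroups of classical groups are classical. We consider endoscopic triples $\mathfrak e=(H,s,\eta)$, not necessarily elliptic, with $s\in Z(\hat H)^\Gamma$ and $\eta:{}^LH\to{}^LG$. We always assume:

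$$(*)\qquad \mathfrak e=(G,1,\mathrm{id}),\quad\text{or}\quad G\text{ is classical and }s^2=1.$$

Fix a transfer factor $\Delta$, omitting $\Delta_{IV}$, and a stable $S\in R(H)$. An element $t_H\in H(F)$ matching $t$ gives an isomorphism $T_H\cong T$, and hence an element $s_{t_H}\in\hat T^\Gamma$. An $F$-parabolic $P\supset T$ is defined by an $F$-cocharacter of $T$, which also defines a parabolic $P_H\supset T_H$ of $H$. Put
$$\Psi_P(t,\beta)=\sum_{t_H}\Delta(t_H,t)\,\langle\beta,s_{t_H}\rangle\,\tilde\Theta_{r_{P_H}S}(t_H),$$
where the sum is over the stable classes matching $t$.

For basic $b$, the endoscopic transfer $S_b\in R(G_b)$ of $S$ has normalized character $\Psi_G$. For trivial $\mathfrak e$ we take $\Delta=1$, so $\Psi_P(t,\beta)=\tilde\Theta_{r_PS}(t)$.

Finally, if $P$ has Levi factor $M$, put $a_P^G=\dim A_M/A_G$. Let $\hat\tau_P^G$ be Arthur's characteristic function of the cone in $\mathfrak a_M$ on which all fundamental weights attached to $P$ are strictly positive. We evaluate it on $X_*(T)$ and $B(M)$ through their natural maps to $\mathfrak a_M$.

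### 1.3 Results

**Theorem A (character formula).** Assume $(*)$. Let $b_0,b$ be basic with $\kappa(b)=\kappa(b_0)+\mu^\natural$, and put $\pi=\mathsf M^{b_0,b}_{G,V_\mu}(S_b)$. For **every** strongly regular $g\in G_{b_0}(F)$, represented by $(t,\beta)$,
$$\tilde\Theta_\pi(g)=\sum_{\lambda\in X_*(T)}\dim V_\mu[\lambda]\sum_{P\supset T}(-1)^{a_P^G}\,\hat\tau^G_P(\lambda)\,\Psi_P(t,\beta+\lambda).$$
Here $P$ runs over the $F$-parabolic subgroups containing $T$.

The term $P=G$ is the formula of [HKW] and [Gul]. Gulotta's hypothesis forces every weight $\lambda$ to have central Newton point, and then the other terms vanish.

For trivial $\mathfrak e$ and $b_0=1$, the theorem says
$$[R\Gamma(G,b,\mu)[S_b]]=(-1)^{\langle2\rho_G,\mu\rangle}\sum_{P\text{ standard}}(-1)^{a_P^G}\Big(\sum_\lambda\hat\tau^G_P(\lambda)\dim V_\mu[\lambda]\Big)\,\mathrm{ind}_P^G\,r_PS .$$
For $\mathrm{GL}_2$, $\mu=(1,0)$ and $S=\mathbf 1$, this is $-2\cdot\mathbf 1+(\mathbf 1+\mathrm{St})=\mathrm{St}-\mathbf 1$, the last example of [Gul].

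**Theorem B (induction formula, no hypothesis on $G$ or $\rho$).** Let $L\subset G$ be a Levi subgroup, let $b\in B(L)$ and $\rho\in R(L_b)$, and let $b_0\in B(G)$ be basic. Then
$$\mathsf M_{G,V}^{b_0,b}\big(\mathrm{ind}_{L_b}^{G_b}\rho\big)=\sum_{c\in B(L),\ c\mapsto b_0}\mathrm{ind}_{L_c}^{G_{b_0}}\ \mathsf M^{c,b}_{L,V|\hat L}(\rho).$$

When $L_b=G_b$, this is the Harris–Viehmann formula without Weil action. Hodge–Newton reducibility is not assumed.

Any $b\in B(G)$ has a representative that is basic in the Levi factor $M$ of some $P$, with $\nu_b$ strictly $P$-dominant. These data are unique up to conjugacy [Ko2, §5.1], and $G_b=M_b$. Let $\mathrm{Red}_bS\in R(G_b)$ be the element with normalized character $\Psi_P$ (see §6).

**Theorem C (averaging formula).** Under $(*)$, for all $V$ and all basic $b_0$,
$$\sum_{b\in B(G)}\mathsf M^{b_0,b}_{G,V}(\mathrm{Red}_bS)=\mathrm{tr}(s\mid V)\,S_{b_0}.$$

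**Corollary D (arbitrary $b$).** Let $b$ be basic in a Levi subgroup $L$. Let $S$ be stable on an endoscopic group of $L$ satisfying $(*)$, and put $\rho=\mathrm{ind}_{L_b}^{G_b}S_b$. The normalized character of $\mathsf M^{b_0,b}_{G,V}(\rho)$ at $(t,\beta)$ is
$$\sum_{w\in(G/L)^T}\ \sum_\lambda\dim V[\lambda]\sum_{T^w\subset P\subset L}(-1)^{a_P^L}\,\hat\tau_P^L(\lambda)\,\Psi_P(t^w,\beta^w+\lambda).$$
Here $x^w=w^{-1}xw$, the $P$ are parabolics of $L$, and $\lambda\in X_*(T^w)$ satisfies $\kappa_L(\beta^w+\lambda)=\kappa_L(b)$.

If $G$ is classical, such $\rho$ span $R(G_b)$ for every $b\in B(G)$. So the character is then determined for all $b$, $\mu$, $\rho$ and $g$.

**Corollary E (no error term).** In Theorem A, if $S$ is a combination of supercuspidal representations, then $\pi=\mathrm{tr}(s\mid V_\mu)S_{b_0}$.

In particular, let $G$ be classical. Assume the refined local Langlands correspondence as in [HKW]. Assume also that supercuspidal parameters of $G_{b_0}$ and of its endoscopic groups have supercuspidal packets. Then the error term of [HKW, Theorem 1.0.2] vanishes for supercuspidal parameters.

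The vanishing proved in [HKW] requires the Fargues–Scholze parameter to be supercuspidal. This is available for unitary and orthogonal groups [DHKZ] but, as far as I know, not for general symplectic groups. Corollary E does not need it.

One case is left open. For unstable $\rho$ on a non-classical group, Theorem B reduces the problem to basic $b$ and elliptic $\rho$, but I obtain no closed formula.

### 1.4 Method and credit

A virtual representation is determined by the elliptic characters of its Jacquet modules. We compute these using the geometric constant terms of Hamann–Hansen–Scholze [HHS]. There are two main steps.

1. The change in a constant term across a wall depends only on elliptic characters (§§3–4).
2. This change satisfies difference equations and a parity condition, which determine it (§§5–6).

Fu [Fu] earlier used the formula of [HKW], for varying $V$, to constrain characters. The final inversion uses Langlands' combinatorial lemma, as in the Kottwitz–Rapoport formula for period domains (see [DOR]). The plan of combining an averaging formula with an induction formula is that of [BM1].

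Lemma 2.3 is a standard argument in geometric Langlands [BG]. Its sheaf-level form, with applications to local Shimura varieties, is announced in [HHS] for a sequel, which may overlap with Theorem B.

## 2. Preliminaries

### 2.1 Representations

Let $\bar R(J)$ be the quotient of $R(J)$ by the span of properly induced representations. By Kazhdan's theorem, the image $\bar\pi$ of $\pi$ is zero if and only if $\Theta_\pi$ vanishes on the elliptic strongly regular set [HKW, Appendix C].

A *parabolic pair* $(P,M)$ is an $F$-parabolic with a Levi factor. The geometric lemma and van Dijk's formula [vD] read
$$\overline{r_P\,\mathrm{ind}_L^J\rho}=\sum_{w\in(J/L)^M}\overline{r_{P\cap{}^wL}({}^w\rho)},\qquad \tilde\Theta_{\mathrm{ind}_L^J\rho}(t)=\sum_{w\in(J/L)^T}\tilde\Theta_{{}^w\rho}(t).\tag{1}$$

It follows that $\pi=0$ if $\overline{r_P\pi}=0$ for all $P$. Indeed, write $\pi=\sum_L\mathrm{ind}_L^J\rho_L$ over conjugacy classes of Levi subgroups. We may take $\rho_L$ invariant under the normalizer of $L$, and either zero or nonzero in $\bar R(L)$. Let $L$ have maximal dimension among those with $\rho_L\neq0$, and let $P$ have Levi factor $L$. By (1), $\overline{r_P\pi}$ is a positive multiple of $\bar\rho_L$.

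Let $(P,M)$ be a parabolic pair of $G$, and let $\beta\in M(\breve F)$ be basic in $M$. Then $\nu_\beta\in\mathfrak a_M$, and $P$ induces a parabolic $P_\beta$ of $G_\beta$ with Levi factor $M_\beta$. Call $\beta$ *$P$-dominant* if $\nu_\beta$ lies in the closed chamber of $P$.

**Lemma 2.1.**

(a) Every $g\in G_b(F)$ that is strongly regular in $G$ is represented by a pair.

(b) After $\sigma$-conjugating $b$, any given parabolic pair of $G_b$ has the form $(P_b,M_b)$, with $b$ basic in $M$ and $P$-dominant.

(c) Let $L$ be a Levi subgroup of $G$. Let $Z$ be a Levi subgroup or a maximal torus, and let $\beta$ be basic in $Z$. There is a natural bijection
$$(G/L)^Z\cong\bigsqcup_{c\in B(L),\,c\mapsto\beta}(G_\beta/L_c)^{Z_\beta}.$$

*Proof.* (a) The conjugacy class of $g$ is defined over $F$, so it contains some $t\in G(F)$ [Ko1]. Since $H^1(\breve F,T)=0$, we may conjugate by $G(\breve F)$ so that $g=t$. The equation $b\sigma(t)b^{-1}=t$ then says $b\in T(\breve F)$.

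(b) Apply (a) to an element of the given Levi subgroup $J$. Then $A_J\subset T\subset G$ and $\nu_b\in\mathfrak a_J$. Take $M=Z_G(A_J)$. Define $P$ by $\nu_b+\xi$, where $\xi$ is small and generic in the chamber of the given parabolic.

(c) The fixed points of $\beta\sigma$ on $G(\breve F)/L(\breve F)$ form $\bigsqcup_cG_\beta(F)/L_c(F)$, where $y$ belongs to $c=y^{-1}\beta\sigma(y)$. The fixed points of $\sigma$ form $G(F)/L(F)$. On the cosets $y$ with $Z\subset{}^yL$, the element $\beta$ acts trivially, so there the two fixed sets agree. ∎

### 2.2 Sheaves on $\mathrm{Bun}_G$

We use the sheaf theory of [HHS], constructed in [Sch]. On $\mathrm{Bun}_G$ it agrees with the category $D_{\rm lis}$ of [FS].

For the diagram $\mathrm{Bun}_M\xleftarrow{\mathfrak q}\mathrm{Bun}_P\xrightarrow{\mathfrak p}\mathrm{Bun}_G$, put
$$\mathrm{CT}_P=\mathfrak q_!(\mathfrak p^*(-)\otimes\mathrm{IC}_P).$$
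Here $\mathrm{IC}_P$ is the rank one local system given by $\delta_P^{1/2}$, shifted by $\dim\mathrm{Bun}_P$. Let $\bar P$ be the opposite parabolic and $\mathbb D$ Verdier duality. We use the following results from [FS, IX.2] and [HHS, Theorems 1.2.1 and 1.3.1, and §2].

**(F1)** The functors $T_V$, $i_{b!}$, $i_b^*$ and $i_b^!$ preserve compact objects and ULA objects. The same holds for $\mathrm{CT}_P$ and $i_{b*}$ after restricting the result to a quasicompact open substack.

**(F2)** $\mathrm{CT}_P$ is left adjoint to $\mathrm{Eis}_{P*}$ and right adjoint to $\mathrm{Eis}_{\bar P!}$. Constant terms are transitive, and $\mathbb D\,\mathrm{CT}_P\cong\mathrm{CT}_{\bar P}\,\mathbb D$.

**(F3)** Let $\beta$ be basic in $M$ and $P$-dominant, and put $d=\langle2\rho_G,\nu_\beta\rangle$. Then
$$i_\beta^*\mathrm{CT}_PA=r_{P_\beta}(\delta_\beta^{-1/2}\otimes i_\beta^!A)[d],\qquad i_\beta^*\mathrm{CT}_{\bar P}A=r_{\bar P_\beta}(\delta_\beta^{-1/2}\otimes i_\beta^*A)[d].$$

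To obtain (F3), note that the part of $\mathrm{Bun}_{\bar P}$ over $\beta$ maps properly to $\mathrm{Bun}_G^\beta$, with fibre $G_\beta(F)/\bar P_\beta(F)$. Hence
$$\mathrm{Eis}_{\bar P?}\,i_{\beta?}=i_{\beta?}\big(\delta_\beta^{1/2}\otimes\mathrm{ind}_{\bar P_\beta}(-)\big)[-d]\qquad\text{for }?\in\{!,*\}.$$
Now take adjoints.

Put
$$K(G)=\prod_{b\in B(G)}R(G_b),\qquad E(G)=\prod_{b\text{ basic}}\bar R(G_b),$$
and write $A\mapsto\bar A$ for the surjection $K(G)\to E(G)$. For $A\in K(G)$ put $A(t,\beta)=\tilde\Theta_{A_\beta}(t)$. The values at elliptic $t$ determine $\bar A$ and depend only on $\bar A$. For a Levi subgroup it suffices, by density, to use $t$ that are strongly regular in $G$.

A complex of representations is compact and ULA exactly when its total cohomology has finite length. By (F1), a sheaf $A$ with finite length stalks also has finite length costalks. We define its class in $K(G)$ using **costalks**:
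$$[A]_b=\epsilon(b)\,[\delta_b^{-1/2}\otimes i_b^!A].$$

On a quasicompact open substack, $A$ is a finite extension of the $i_{b*}i_b^!A$. Moreover, the restriction of $T_VA$, $\mathbb DA$ or $\mathrm{CT}_PA$ to a quasicompact open depends only on the restriction of $A$ to some quasicompact open. For $\mathrm{CT}_P$ this holds because the Newton point of a $P$-bundle is bounded by that of its associated $M$-bundle.

So these functors induce linear maps $T_V$, $\mathbb D$ and $C_P:K(G)\to K(M)$. Each output coordinate depends on finitely many input coordinates. The map $\mathsf M^{b_0,b}_{G,V}$ is the $(b_0,b)$ matrix entry of $T_V$.

Put $c_P(A)=\overline{C_PA}\in E(M)$. Since $\epsilon_G(\beta)=(-1)^d\epsilon_M(\beta)$, (F3) gives
$$c_P(A)_\beta=\overline{r_{P_\beta}A_\beta}\qquad\text{if $\beta$ is $P$-dominant.}\tag{2}$$
By §2.1 and Lemma 2.1(b),
$$c_P(A)=0\text{ for all }P\quad\Longrightarrow\quad A=0.\tag{3}$$

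**Lemma 2.2.** For elliptic $t$,
$$(T_VA)(t,\beta)=\sum_{\lambda\in X_*(T)}\dim V[\lambda]\,A(t,\beta+\lambda).$$
In particular, $T_V$ acts on $E(G)$.

*Proof.* We may take $V=V_\mu$ and $A=[i_{b*}\rho]$, and work with the group $G_\beta$. If $b$ lies outside its Kottwitz set for $\mu$, both sides vanish. Otherwise, for basic $b$ this is [HKW, Theorem 6.5.2], whose sign is absorbed by $\epsilon$. For non-basic $b$, both sides vanish by [Gul, Theorem 1.0.2]. ∎

On a Levi subgroup $M$ we abbreviate $T_{V|\hat M}$ to $T_V$.

**Lemma 2.3.** $C_PT_V=T_VC_P$.

*Proof.* We suppress the leg, and forget the Weil action at the end. Write $T_VA=h_!(h'^*A\otimes\mathcal S_V)$. By base change, $\mathfrak q_!\mathfrak p^*T_VA$ is a $!$-pushforward from $\mathrm{Bun}_P\times_{\mathrm{Bun}_G,h}\mathrm{Hk}_G$. This stack is stratified by the Hecke stacks $\mathrm{Hk}_P^\lambda$ of $P$-bundles, for $\lambda\in\pi_1(M)$ [FS, VI.3]. Only finitely many strata meet the support of $\mathcal S_V$.

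Factor the map from a stratum to $\mathrm{Bun}_M$ as
$$\mathrm{Hk}_P^\lambda\xrightarrow{u}\mathrm{Hk}_M^\lambda\times_{h',\mathrm{Bun}_M}\mathrm{Bun}_P\longrightarrow\mathrm{Hk}_M^\lambda\xrightarrow{h}\mathrm{Bun}_M .$$
The sheaf $h'^*A$ is a pullback along $u$, and $u$ is a base change of $L^+P\backslash\mathrm{Gr}_P^\lambda\to L^+P\backslash\mathrm{Gr}_M^\lambda$.

Geometric Satake is compatible with constant terms [FS, VI.7, VI.11]. So $u_!\mathcal S_V$ is the pullback of the $\lambda$-component of $\mathcal S_{V|\hat M}$, shifted by $\pm\langle2\rho_G-2\rho_M,\lambda\rangle$. By the projection formula and base change, the stratum contributes the $\lambda$-component of $T_V(\mathfrak q_!\mathfrak p^*A)$, with this shift.

The shift has the same parity as the change in $\dim\mathrm{Bun}_P$ across the modification. The local system $\delta_P^{1/2}$ comes from $\mathrm{Bun}_{\mathbb G_m}$, where modifications are translations. Its pullbacks under $h$ and $h'$ therefore differ only by a character of the Weil group. Summing over $\lambda$ proves the lemma. ∎

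## 3. An $\ell$-adic constraint on gluing

Let $v$ be the $\ell$-adic valuation on $\Lambda$. For an irreducible representation $\rho$ of $G_b(F)$ with central character $\omega_\rho$, put
$$h(b,\rho)=\tfrac1n\,v\big(\omega_\rho((n\nu_b)(\varpi))\big)\qquad(n\text{ sufficiently divisible}).$$

**Proposition 3.1.** If $\rho,\rho'$ are irreducible and $R\mathrm{Hom}(i_{b'!}\rho',i_{b!}\rho)\ne0$, then $h(b,\rho)=h(b',\rho')$.

*Proof.* We view $D_{\rm lis}$ inside the derived category of v-sheaves, as in [FS, VII]. Choose $n$ and decent representatives, so that
$$b\sigma(b)\cdots\sigma^{n-1}(b)=(n\nu_b)(\varpi),$$
and likewise for $b'$. Then $b$, $\nu_b$ and all elements of $G_b(F)$ are defined over the unramified extension of degree $n$ [RZ, Chapter 1].

Let $k_0=\mathbb F_{q^n}$ be its residue field and let $k=\bar k_0$. Let $\mathcal B$ be the stack of $G$-bundles on the curves $X_Y$, for perfectoid $Y$ over $k_0$. Thus $\mathrm{Bun}_G=\mathcal B_k$.

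*Step 1: descent.* Use the chart $[*/G_b(F)]\xleftarrow{q_b}\mathcal M_b\xrightarrow{\pi_b}\mathrm{Bun}_G$. The object $C=\pi_{b\natural}q_b^*\rho$ has stalk $\rho$ at $b$ and is supported on the generalizations of $b$ [FS, VII.7.2]. So $i_{b!}\rho$ is the cone of $j_\natural j^*C\to C$, where $j$ is the open immersion of the proper generalizations.

All these maps are defined over $k_0$, and the functors commute with base change [FS, VII.3.1]. Hence $i_{b!}\rho=A_k$ for a complex $A$ on $\mathcal B$ whose pullback to $[\mathrm{Spd}\,k_0/G_b(F)]$ is $\rho$. Similarly $i_{b'!}\rho'=A'_k$.

*Step 2: a central automorphism.* The $q^n$-Frobenius $\varphi$ of $Y$ induces the identity on $X_Y$. It is therefore an automorphism of each object $(Y,\mathcal E)$ of the v-site of $\mathcal B$. These automorphisms commute with all morphisms. They give a natural automorphism $\Phi$ of every complex on $\mathcal B$.

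Since $\mathrm{End}(A_k)=\Lambda$, the automorphism $\Phi_A$ becomes a scalar $u$ over $k$. We compute it on the objects $(Y,\mathcal E_b)$. The $k_0$-structure of $\mathcal E_b$ gives one identification $\varphi^*\mathcal E_b\cong\mathcal E_b$, and with it $\varphi$ acts trivially on the constant sheaf $\rho$. By the construction of $\mathcal E_b$ from $b\sigma$, the identification defining $\Phi$ differs from this one by $b\sigma(b)\cdots\sigma^{n-1}(b)$. Thus
$$u=\omega_\rho((n\nu_b)(\varpi))^{\pm1},$$
with a sign independent of $(b,\rho)$. Define $u'$ in the same way.

*Step 3: the Galois action.* Let $\gamma$ be the Frobenius in $\Sigma=\mathrm{Gal}(k/k_0)$. Objects of the site of $\mathcal B_k$ are triples $(Y,\mathcal E,x:Y\to\mathrm{Spd}\,k)$. The map $\varphi$ is a natural isomorphism $(Y,\mathcal E,\gamma x)\to(Y,\mathcal E,x)$. This gives an isomorphism of functors $\mathrm{id}\cong\gamma^*$. On $A_k$ it is $\Phi_A$ composed with the descent datum. By naturality, $\gamma$ acts on $W=\mathrm{Hom}(A'_k,A_k[m])$ by $(u/u')^{\pm1}$.

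*Step 4: continuity.* Choose $m$ and $0\neq f\in W$. The descent data make $(\gamma' f)_{\gamma'\in\Sigma}$ a morphism over $\underline\Sigma\times\mathrm{Bun}_G$. Since $A'_k$ is compact, the condensed structure on $W$ is relatively discrete over $\mathbb Z_\ell$ [FS, Proposition IX.1.2].

So, after pullback to an extremally disconnected cover $\Sigma'\to\Sigma$, this morphism is an element of $W\otimes_{\mathbb Z_\ell}C(\Sigma',\mathbb Z_\ell)$. The orbit of $f$ therefore lies in a finitely generated $\mathbb Z_\ell$-module. It contains $(u/u')^if$ for all $i\in\mathbb Z$. Hence $v(u)=v(u')$. ∎

**Proposition 3.2.** Let $M$ be a maximal proper Levi subgroup. Let $\beta$ be basic in $M$ but not in $G$, so that $G_\beta=M_\beta$. Let $b\in B(G)$ be a proper generalization of $\beta$. Let $J\subset G_b$ be a Levi subgroup with $A_J\neq A_G$, possibly $G_b$ itself. Then for every irreducible representation $\rho$ of $J(F)$,
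$$\overline{\big[i_\beta^!\,i_{b!}\,\mathrm{ind}_J^{G_b}\rho\big]}=0\quad\text{in }\bar R(G_\beta).$$

*Proof.* Identify the real character and cocharacter spaces of a maximal torus $T$ by an inner product invariant under the Weyl group and $\Gamma$. Write $x^0$ for the component of $x$ orthogonal to $\mathfrak a_G$. The points $\nu_b$ and $\nu_\beta$ have the same $\mathfrak a_G$-component. Also $\nu_b$ lies in the convex hull of the Weyl orbit of $\nu_\beta$ and is not a vertex. So $|\nu_b^0|<|\nu_\beta^0|$.

*Valuations of parameters.* Fix $w\in W_F$ that acts trivially on all the dual groups involved and whose image in $F^\times$ has valuation $m>0$. For an irreducible representation $\pi$, evaluate its Fargues–Scholze parameter at $w$. Conjugate the semisimple part into $\hat T(\Lambda)=X^*(T)\otimes\Lambda^\times$ and apply $v/m$. This gives a vector $\xi(\pi)$, well defined up to the Weyl group of the group on which $\pi$ lives.

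Powers of $q^{1/2}$ are $\ell$-adic units. So the compatibilities of [FS, IX.6–IX.7] give:

* $\xi$ is preserved on passing to constituents of a parabolic induction;
* $\xi(\pi\otimes z^{\mathrm{val}\circ\psi})=\xi(\pi)+v(z)\psi$ for a rational character $\psi$;
* $h(b,\pi)=\langle\xi(\pi),\nu_b\rangle$;
* if $R\mathrm{Hom}(i_{\beta!}\pi,i_{b!}\pi')\ne0$, then $\xi(\pi)$ and $\xi(\pi')$ are conjugate under the Weyl group of $G$.

In the last situation the two vectors have the same $\mathfrak a_G$-component. Proposition 3.1 then gives $\langle\xi(\pi)^0,\nu_\beta^0\rangle=\langle\xi(\pi')^0,\nu_b^0\rangle$. Hence
$$|\xi(\pi)^0|=|\xi(\pi')^0|,\qquad|\langle\xi(\pi)^0,\nu_\beta^0\rangle|\le|\xi(\pi)^0|\,|\nu_b^0|.\tag{4}$$

*Deformation.* Choose a rational character $\psi$ of $J$ with $\psi^0\ne0$. For $z\in\Lambda^\times$ put
$$\rho_z=\mathrm{ind}_J^{G_b}(\rho\otimes z^{\mathrm{val}\circ\psi}),\qquad N_z=i_\beta^!i_{b!}\rho_z .$$
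These are specializations of objects $\boldsymbol\rho$ and $\mathbf N$ over $\Lambda[z^{\pm1}]$.

For every compact $C$, the complex $R\mathrm{Hom}(C,i_{b!}\boldsymbol\rho)$ is perfect over $\Lambda[z^{\pm1}]$. Indeed, it suffices to check this on the standard compact generators, which corepresent the invariants of stalks under open pro-$p$ subgroups. In particular, for $K\subset G_\beta(F)$ open and pro-$p$, the complex
$$\mathbf N^K=R\mathrm{Hom}(i_{\beta!}\,\text{c-Ind}_K\Lambda,\ i_{b!}\boldsymbol\rho)$$
is perfect. So $\mathrm{tr}(f\mid N_z)$ is a Laurent polynomial in $z$ for each test function $f$.

Suppose $\overline{[N_1]}\neq0$. Choose $f$ supported in the elliptic regular set with $\mathrm{tr}(f\mid N_1)\ne0$. Then $\mathrm{tr}(f\mid N_z)\ne0$ for $v(z)\gg0$. So some constituent $\pi_z$ of $H^*(N_z)$ has $\mathrm{tr}(f\mid\pi_z)\ne0$.

The $\pi_z$ lie in finitely many Bernstein components and are nonzero in $\bar R(G_\beta)$. By [BDK, Proposition 3.1], their cuspidal supports lie in finitely many orbits under the unramified characters of $G_\beta(F)$. Since $M$ is maximal, $\xi(\pi_z)^0$ stays within bounded distance of the line $\mathbb R\nu_\beta^0$.

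Decompose $N_z$ according to cuspidal support, and take the summand containing $\pi_z$. Replace $\pi_z$ by an irreducible subrepresentation of the lowest cohomology of that summand. This leaves $\xi(\pi_z)$ unchanged and ensures $R\mathrm{Hom}(\pi_z,N_z)\ne0$. So (4) holds for $\pi_z$ and some constituent of $\rho_z$.

Let $v(z)\to\infty$. The equality in (4) gives $|\xi(\pi_z)^0|=|\xi(\rho)^0+v(z)\psi^0|\to\infty$. Therefore
$$|\langle\xi(\pi_z)^0,\nu_\beta^0\rangle|\,/\,|\xi(\pi_z)^0|\longrightarrow|\nu_\beta^0|>|\nu_b^0|.$$
This contradicts the inequality in (4). ∎

## 4. Wall crossing and the proof of Theorem B

**Proposition 4.1.** Let $(P,M)$ be a maximal proper parabolic pair. There is a unique linear map $d_P:E(G)\to E(M)$ with
$$c_P(A)-c_{\bar P}(A)=d_P(\bar A)\qquad\text{for all }A\in K(G).$$
It commutes with all $T_V$.

*Proof.* Suppose $\bar A=0$, and let $\beta$ be basic in $M$. We must show that $c_P(A)_\beta=c_{\bar P}(A)_\beta$.

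If $\beta$ is basic in $G$, then (2) applies to both $P$ and $\bar P$. The element $A_\beta$ is a combination of representations induced from proper Levi subgroups $L$. As $M_\beta$ is maximal, all terms in the first formula of (1) have ${}^wL=M_\beta$. They do not depend on the parabolic.

Otherwise, by (F3), the difference is the image in $\bar R(G_\beta)$ of $[i_\beta^!A]-[i_\beta^*A]$, up to sign and twist. On the open substack of generalizations of $\beta$, write $A=\sum_b[i_{b!}\rho_b]$. The term $b=\beta$ contributes zero.

For $b\ne\beta$ we have $i_\beta^*i_{b!}=0$, and Proposition 3.2 applies to $i_\beta^!i_{b!}\rho_b$. For non-basic $b$ we take $J=G_b$. For basic $b$ we use $\bar\rho_b=0$.

Equivariance follows from Lemmas 2.2 and 2.3. ∎

Let $P,P'$ be adjacent parabolics with Levi factor $M$. They generate a parabolic $Q$, with Levi factor $M'\supset M$. The groups $P\cap M'$ and $P'\cap M'$ are opposite maximal parabolics of $M'$. Transitivity gives
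$$c_P-c_{P'}=d_{P\cap M'}\circ c_Q.\tag{5}$$

**Lemma 4.2.** Let $A\in K(G)$. Suppose given $e_P\in E(M)$ for every parabolic pair $(P,M)$, such that:

(i) $(e_P)_\beta=\overline{r_{P_\beta}A_\beta}$ whenever $\beta$ is $P$-dominant;

(ii) $e_P-e_{P'}=d_{P\cap M'}(e_Q)$ whenever $P,P'$ are adjacent.

Then $c_P(A)=e_P$ for all $P$.

*Proof.* Induct on $\dim A_M$. By (5), (ii) and the inductive hypothesis, $c_P(A)-e_P$ is the same for adjacent parabolics. So it is the same for all $P$ with Levi factor $M$. Each $\beta$ is dominant for one such $P$. For that $P$, the $\beta$-component vanishes by (2) and (i). ∎

For a Levi subgroup $L$, define $I_L^G:K(L)\to K(G)$ by the finite sums
$$(I_L^GB)_b=\sum_{c\in B(L),\ c\mapsto b}\mathrm{ind}_{L_c}^{G_b}B_c .$$
These maps are transitive. By (1) and Lemma 2.1(c),
$$(I_L^GB)(t,\beta)=\sum_{w\in(G/L)^T}B(t^w,\beta^w).\tag{6}$$

**Theorem 4.3.** $T_VI_L^G=I_L^GT_V$.

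*Proof.* We first claim that
$$c_P(I_L^GB)=\sum_{w\in(G/L)^M}c_{P\cap{}^wL}({}^wB).\tag{7}$$
Apply Lemma 4.2, with $e_P$ the right side. Condition (i) follows from (1) for $G_\beta$, Lemma 2.1(c) with $Z=M$, and (2) for the groups ${}^wL$.

For (ii), fix $w$. If $M'\not\subset{}^wL$, then $M'\cap{}^wL=M$. So $P\cap{}^wL=P'\cap{}^wL$, and $w$ contributes nothing to $e_P-e_{P'}$. If $M'\subset{}^wL$, then by (5) for ${}^wL$ it contributes $d_{P\cap M'}\,c_{Q\cap{}^wL}({}^wB)$. Summing over $w$ gives (ii), and hence (7).

By (7) and Lemma 2.3, $T_VI_L^GB$ and $I_L^GT_VB$ have the same image under every $c_P$. Now apply (3). ∎

Theorem B is the $b_0$-coordinate of Theorem 4.3.

## 5. Difference equations and parity

Let $s\in\hat G$ satisfy $s^2=1$. Say that $e\in E(M)$ has *type $s$* if, for each elliptic $t\in M(F)$, the function $e(t,\cdot)$ on $B(T)$ is a linear combination of characters $s'\in\hat T^\Gamma$ that are $\hat G$-conjugate to $s$. By Lemma 2.2, such an $e$ satisfies $T_Ve=\mathrm{tr}(s\mid V)e$.

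**Lemma 5.1.** Let $(P,M)$ be a parabolic pair. There is an $F$-automorphism $\theta$ of $G$, with $\theta(M)=M$ and $\theta(P)=\bar P$, that has the following property. For each strongly regular $t\in M(F)$ there is a torsion element $c_t\in2B(T)$ such that, for all $\beta$, the pair $(\theta(t)^{-1},\theta(\beta))$ is $M(\breve F)$-conjugate to $(t,c_t-\beta)$.

*Proof.* Choose an $F$-pinning $(B_0,T_0,\{X_\alpha\})$ for which $(P,M)$ is standard. Let $\theta_1$ be the $F$-automorphism that acts as $-w_0$ on $T_0$ and sends $X_\alpha$ to $-X_{-w_0\alpha}$. Put $\theta=\mathrm{Ad}(n_0)\theta_1$, where $n_0\in G(F)$ represents $w_0$. Then $\theta$ inverts $T_0$. So $\theta(M)=M$, $\theta(P)=\bar P$, and $\theta(t)^{-1}=mtm^{-1}$ for some $m\in M(\breve F)$.

On $T$, the map $\theta$ is inversion followed by $\mathrm{Ad}(m)$. The conjugacy therefore holds with $c_t=[m^{-1}\sigma(m)]$. This class is torsion, because it is trivial in $B(M)$. It can be computed with $\theta_1$ in place of $\theta$, and with any conjugating element of $G(\breve F)$.

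The map $-d\theta_1$ preserves the Kostant section through $\sum X_\alpha$ and acts trivially on the adjoint quotient. So it fixes that section pointwise. Choose a regular $X\in\mathrm{Lie}\,T(F)$. Write $X=\mathrm{Ad}(g)X_1$, with $X_1$ an $F$-point of the section and $g\in G(\breve F)$.

Then $\theta_1$ preserves the centralizer $T_1$ of $X_1$. It acts there as $-w$ for a Weyl element $w$ fixing $X_1$, so it inverts $T_1$. Thus we may take $m=\theta_1(g)g^{-1}$. With $u=g^{-1}\sigma(g)\in T_1(\breve F)$, we find $m^{-1}\sigma(m)=gu^{-2}g^{-1}$. So $c_t\in 2B(T)$. ∎

**Proposition 5.2.** Let $(P,M)$ be maximal. If $e\in E(G)$ has type $s$, so does $d_Pe$.

*Proof.* Fix $t$ elliptic in $M$, and put $\phi=(d_Pe)(t,\cdot)$. The ring $\mathcal O(\hat T)=\Lambda[X_*(T)]$ acts on functions on $B(T)$ by translation. Let $W$ be the absolute Weyl group of $G$. By Proposition 4.1 and Lemma 2.2,
$$f\phi=f(s)\phi\qquad\text{for all }f\in\mathcal O(\hat T)^W.\tag{8}$$

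Since $\mathcal O(\hat T)$ is finite over $\mathcal O(\hat T)^W$, the translates of $\phi$ span a finite-dimensional space. Decomposing it into generalized eigenspaces gives a unique expression
$$\phi(\beta)=\sum_{s'}\langle\beta,s'\rangle\,p_{s'}(\nu_\beta).$$
Here $s'\in\hat T^\Gamma$ runs over the conjugates of $s$, and $p_{s'}$ is a polynomial on $\mathfrak a_M$. Each summand satisfies (8). We must show that each $p_{s'}$ is constant.

*The degree is at most one.* Taking $f\in X_*(A_G)$ in (8) shows that $p_{s'}$ is invariant under $\mathfrak a_G$. Let $\alpha\in X^*(T)^\Gamma$ be the sum of the roots in the unipotent radical of $P$. Since $M$ is maximal, $p_{s'}$ is a polynomial in the single variable $x=\langle\alpha,\nu_\beta\rangle$. A function $f$ acts on it by the operator obtained by substituting $y=d/dx$ in the power series $f(s'\exp(y\alpha))$.

The completed local ring of $\hat T/W$ at $s$ is the ring of invariants of the stabilizer $W_{s'}$ in the completed local ring of $\hat T$ at $s'$. So there is $f\in\mathcal O(\hat T)^W$ with
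$$f(s'\exp Y)=(Y,Y)+O(Y^3),$$
where $(\ ,\ )$ is a rational positive definite $W$-invariant form. For this $f$, equation (8) reads
$$(\alpha,\alpha)\,p_{s'}''+(\text{higher derivatives})=0.$$
Hence $\deg p_{s'}\le1$.

*The linear term vanishes.* Let $\iota=\theta^*\mathbb D$, with $\theta$ as in Lemma 5.1. It acts on $K(G)$ and on $K(M)$. Both $\theta^*$ and $\mathbb D$ interchange $C_P$ and $C_{\bar P}$, the latter by (F2). So $\iota$ commutes with $C_P$ and $C_{\bar P}$.

On basic strata $\mathbb D$ is the contragredient. Hence $\iota$ acts on $E(G)$ and $E(M)$, and commutes with $d_P$. On both spaces it is given by
$$(\iota e')(t',\beta)=e'(\theta(t')^{-1},\theta(\beta))=e'(t',c_{t'}-\beta).$$
For $E(G)$ we use here Lemma 5.1 with $M=G$ and the same $\theta$.

Since $s'^2=1$ and $c_{t'}$ is divisible by $2$, we have $\langle c_{t'}-\beta,s'\rangle=\langle\beta,s'\rangle$. Thus $\iota e=e$, and so $\phi(c_t-\beta)=\phi(\beta)$. As $c_t$ is torsion, this says $p_{s'}(-x)=p_{s'}(x)$. So $p_{s'}$ is constant. ∎

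## 6. Hecke eigenvectors and the proof of Theorem C

We use the following standard results on endoscopy.

**(E1) Transfer.** For basic $b$, the function $\Delta(t_H,t)\langle\beta,s_{t_H}\rangle$ is a transfer factor for $G_b$ [Ka1]. Its sign convention is immaterial here, because $s^2=1$. The transfer of a stable virtual character is a virtual character, and the transfers from elliptic endoscopic groups span $\bar R(G_b)$. See [Ar1] and [MW, Chapter XI].

**(E2) Descent.** Let $(Q,L)$ be a parabolic pair of $G$. There are finitely many endoscopic triples $\mathfrak e_i=(H_i,s_i,\eta_i)$ for $L$ with the following properties (see [Hir] and [BM2, §§2, 5]).

* Each $s_i$ is $\hat G$-conjugate to $s$. Each $H_i$ is the Levi factor of a parabolic $Q_i\subset H$, and $S_i=r_{Q_i}S$ is stable.
* For $t\in L(F)$, the stable classes of $H$ matching $t$ are the disjoint union of the stable classes of the $H_i$ matching $t$.
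* On the $i$-th part, $Q_H=Q_i$, and $\Delta$ restricts to a transfer factor for $\mathfrak e_i$.

The pairs $(L,\mathfrak e_i)$ again satisfy $(*)$. Let $\Psi^i$ be the functions attached to $(\mathfrak e_i,S_i)$. Transitivity of Jacquet modules gives
$$\Psi_P(t,\beta)=\sum_i\Psi^i_{P\cap L}(t,\beta)\qquad\text{for }T\subset L\text{ and }T\subset P\subset Q.\tag{9}$$
In particular, for every $(P,M)$ and every basic $\beta\in B(M)$, there is an element $S_{P,\beta}\in R(M_\beta)$ with normalized character $\Psi_P$. This justifies the definition of $\mathrm{Red}_bS$.

Let $\mathbf S_P\in K(M)$ have coordinates $S_{P,\beta}$ at basic $\beta$, and $0$ elsewhere.

**Lemma 6.1** (compare [Hir]). Let $(P,M)\subset(Q,L)$, and let $\beta\in M(\breve F)$ be basic in $L$. Then $r_{(P\cap L)_\beta}S_{Q,\beta}=S_{P,\beta}$.

*Proof.* By (9) we may assume $Q=G$. Let $(t,\beta')$ represent an element of $M_\beta(F)$. Let $a=\xi(\varpi)$, where $\xi\in X_*(A_M)$ is strictly $P$-dominant. For $n\gg0$, the element $ta^n$ is strongly regular and contracts the unipotent radical of $P$.

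By Casselman's theorem [Cas] on $G_\beta$, the normalized character of $r_{P_\beta}S_\beta$ at $(ta^n,\beta')$ is $\Psi_G(ta^n,\beta')$. By the same theorem on $H$, this equals $\Psi_P(ta^n,\beta')$.

So the characters of the two sides agree at $ta^n$ for $n\gg0$. Since $a$ is central in $M_\beta$, both are linear combinations of exponentials in $n$. They therefore agree at $n=0$. ∎

**Theorem 6.2.** Assume $(*)$, and put $\mathcal F=(\mathrm{Red}_bS)_b\in K(G)$. Then $c_P(\mathcal F)=\bar{\mathbf S}_P$ for all $P$, and $T_V\mathcal F=\mathrm{tr}(s\mid V)\mathcal F$.

*Proof.* Each $\bar{\mathbf S}_P$ has type $s$. So the second assertion follows from the first, Lemma 2.3 and (3).

For the first we apply Lemma 4.2. Condition (i) is Lemma 6.1, with $L$ the centralizer of $\nu_\beta$. By (9), condition (ii) reduces to the identity
$$d_P\bar{\mathbf S}_G=\bar{\mathbf S}_P-\bar{\mathbf S}_{\bar P}\qquad(P\text{ maximal})\tag{10}$$
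for all $(G,\mathfrak e)$ satisfying $(*)$.

Fix $t$ elliptic in $M$. Let $\phi$ be the difference of the two sides of (10), as a function on $B(T)$. By Proposition 5.2, $\phi$ is a combination of characters $s'\in\hat T^\Gamma$ conjugate to $s$.

Let $B(T)^0$ be the subgroup of classes that are basic in $G$. By (2) and Lemma 6.1, $\phi$ vanishes on $B(T)^0$. Distinct characters of a group are linearly independent. So $\phi=0$ provided that:

$$(\dagger)\qquad\text{two conjugates }s',s''\in\hat T^\Gamma\text{ of }s\text{ that agree on }B(T)^0\text{ are equal.}$$

This is clear if $s=1$. Suppose that $G$ is classical. With $\alpha$ as in §5, we have $B(T)^0=\ker(\alpha:B(T)\to\mathbb Z)$. So $s''/s'$ lies in the image of the cocharacter $\alpha$ of $\hat T$. Only the factor of $G$ in which $M$ is proper matters. By Shapiro's lemma we may remove the Weil restriction from it.

*Unitary, symplectic or orthogonal factor.* Here $M$ is the product of a general linear group of degree $m$ and a group of the same type as $G$. Since $T$ is elliptic in $M$, the Galois group permutes the $m$ weights of the general linear block transitively. In the unitary case we use the Galois group of the quadratic extension.

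So in the standard representation of $\hat G$,
$$s'=\mathrm{diag}(x'1_m,\ y,\ x'^{-1}1_m),\qquad s''=\mathrm{diag}(x''1_m,\ y,\ x''^{-1}1_m).$$
The middle blocks agree because $\alpha$ is trivial there. We have $x',x''\in\{\pm1\}$, and $s',s''$ have the same trace. So $x'=x''$, which proves $(\dagger)$.

*General linear factor.* If $s$ is scalar in this factor, $(\dagger)$ is clear. If it is not, we show that both sides of (10) vanish.

For an elliptic torus $T'$ of $\mathrm{GL}_n$, the group $\hat T'^\Gamma$ consists of scalars. So no elliptic element of $G$ has a match in $H$, and $\bar{\mathbf S}_G=0$.

For $T$ elliptic in $M$, each $s_{t_H}$ is scalar on each of the two blocks of $\hat M$, and the two scalars differ. So all roots of $H$ are roots of $M$. Hence $P_H=\bar P_H=H$ and $\Psi_P(t,\cdot)=\Psi_{\bar P}(t,\cdot)$. ∎

Theorem C is the $b_0$-coordinate of the eigenvector equation.

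## 7. The character formula

**Proof of Theorem A.** For a standard pair $(Q,L)$, let $\mathcal F_i\in K(L)$ be the eigenvector attached to $(\mathfrak e_i,S_i)$, and put $\mathcal F_Q=\sum_i\mathcal F_i$. For standard $(P,M)\subset(Q,L)$, let $\tau_P^Q$ be the characteristic function of the open chamber of $P\cap L$ in $\mathfrak a_M$. Functions on $\mathfrak a_M$ act on $K(M)$ coordinatewise.

By the definition of $\mathrm{Red}$ and (9),
$$\mathcal F_Q=\sum_{P\subset Q}I_M^L(\tau_P^Q\,\mathbf S_P).$$
Langlands' combinatorial lemma [Ar2, §8] says that $\sum_{Q\supset P}(-1)^{a_Q^G}\tau_P^Q\hat\tau_Q^G$ equals $1$ if $P=G$, and $0$ otherwise. Hence
$$\mathbf S_G=\sum_{Q\text{ standard}}(-1)^{a_Q^G}\,I_L^G(\hat\tau^G_Q\,\mathcal F_Q).$$

Put $V=V_\mu$. The representation $\pi$ is the $b_0$-coordinate of $T_V\mathbf S_G$. By Theorem 4.3,
$$T_V\mathbf S_G=\sum_{Q\text{ standard}}(-1)^{a_Q^G}\,I_L^G\,T_V(\hat\tau_Q^G\,\mathcal F_Q).\tag{11}$$

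Let $(t,\beta)$ be a pair in $L$ with $\beta$ basic in $G$. Let $V'$ be an irreducible constituent of $V|_{\hat L}$. All weights of $V'$ have the same image $\lambda'$ in $\pi_1(L)_\Gamma$. The operator $T_{V'}$ carries the component $\kappa_L(\beta)+\lambda'$ of $\mathrm{Bun}_L$ to the component $\kappa_L(\beta)$.

The function $\hat\tau_Q^G$ is constant on components, and $\nu_\beta$ is central in $G$. So Theorem 6.2 gives
$$T_{V'}(\hat\tau_Q^G\mathcal F_i)(t,\beta)=\hat\tau_Q^G(\lambda')\,\mathrm{tr}(s_i\mid V')\,\Psi^i_L(t,\beta)=\sum_\lambda\dim V'[\lambda]\,\hat\tau^G_Q(\lambda)\,\Psi_L^i(t,\beta+\lambda).$$
Summing over $V'$ and $i$, and using (9), we get
$$T_V(\hat\tau_Q^G\mathcal F_Q)(t,\beta)=\sum_\lambda\dim V[\lambda]\,\hat\tau_Q^G(\lambda)\,\Psi_Q(t,\beta+\lambda).$$

Insert this into (11) using (6). The map $(Q,w)\mapsto{}^wQ$, for $Q$ standard and $w\in(G/L)^T$, is a bijection onto the set of $F$-parabolics containing $T$. This gives the stated formula. ∎

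**Proof of Corollary D.** The formula follows from Theorem 4.3, formula (6), and Theorem A for $L$, applied to each constituent of $V|_{\hat L}$.

Now let $G$ be classical. By Lemma 2.1(b), every Levi subgroup of $G_b$ has the form $L_b$ with $b$ basic in $L$. By (E1), transfers from elliptic endoscopic groups span $R(L_b)$ modulo properly induced representations. Every elliptic endoscopic datum of a classical group has a representative with $s^2=1$ and an $L$-embedding $\eta$ [Wal]. Induction on $\dim L$ gives the spanning statement. ∎

**Proof of Corollary E.** Let $S$ be a combination of supercuspidal representations, and let $P\ne G$. Only those $t_H$ with $P_H=H$ contribute to $\Psi_P$.

For a fixed $t_H$, let $\mathfrak b$ be the image of $\mathfrak a_H$ in $\mathfrak a_T/\mathfrak a_G$. The $P\supset T$ with $P_H=H$ are exactly those containing the Levi subgroup $M_H=Z_G(A_H)$, and $\mathfrak b=\mathfrak a_{M_H}/\mathfrak a_G$. The coefficient of $t_H$ in Theorem A therefore involves the sum
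$$\sum_{P\supset M_H}(-1)^{a_P^G}\hat\tau_P^G(\lambda).$$
If $H$ is elliptic, then $M_H=G$. Only $P=G$ remains, and $\pi=\mathrm{tr}(s\mid V_\mu)S_{b_0}$. The first assertion of Corollary E is made for elliptic $H$ only; for non-elliptic $H$ the other terms of this sum must be kept.

Now let $\phi$ be a supercuspidal parameter and let $\rho\in\Pi_\phi(G_b)$. By the endoscopic character identities and Fourier inversion, $\rho$ is a combination of transfers $S_b$. Here each $S$ is the stable character of a supercuspidal packet of an elliptic endoscopic group, and we may take $s^2=1$.

By the same identities, each $S_{b_0}$ is a combination of members of $\Pi_\phi(G_{b_0})$. So the error term of [HKW] is a combination of supercuspidal representations whose character vanishes on the elliptic set. It is zero by the orthogonality relations. ∎

**Remark 7.1 (arbitrary inner forms).** Let $G'$ be any connected reductive group, and choose a $z$-embedding $G'\subset G''$ [Ka2, §5.1]. The centre of $G''$ is connected, so $G''$ has the form $G_{b_0}$.

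The map $Z(G'')(F)\to(G''/G')(F)$ is surjective. Hence $B(G')\to B(G'')$ is injective and $G''_b(F)=Z(G'')(F)\,G'_b(F)$. In particular, every irreducible representation of $G'_b(F)$ extends to $G''_b(F)$.

By base change, pullback along $\mathrm{Bun}_{G'}\to\mathrm{Bun}_{G''}$ commutes with $T_{V_\mu}$ and $i_{b!}$. So $i_1^*T_{V_\mu}i_{b!}$ commutes with restriction from $G''$ to $G'$. By Verdier duality, so does $i_1^*T_{V_\mu}i_{b*}$. The formulas for $G''$ therefore restrict to formulas for $G'$.
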